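\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title{Heights and sum-product estimates: the exponent $3/2$ for sums and ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite $A\subset\C\setminus\{0\}$ satisfies $|A\pm A|\,|A/A|\ge|A|^{3-o(1)}$. The exponent $3$ is best possible. We also prove $|A(A\pm A)|\ge|A|^{2-o(1)}$, and we raise the real sum-product exponent to $35/26$. The first two results use the product formula in number fields and entropy, and no incidence geometry.
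\end{abstract}
\maketitle

\section{Introduction}

Erd\H os and Szemer\'edi \cite{ES} conjectured that $\max(|A+A|,|AA|)\ge|A|^{2-o(1)}$ for finite sets of integers. Over $\R$ this is false, by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. The best lower bounds we know of for this problem and its standard variants are as follows. We omit $o(1)$ terms in exponents.

\begin{itemize}
\item \emph{Sums.} Solymosi \cite{So} proved $|A+A|^2|AA|\ge|A|^4$ over $\R$, and the same with $A/A$ in place of $AA$. This gives the exponent $4/3$, which Konyagin and Rudnev \cite{KR} extended to $\C$. Konyagin and Shkredov \cite{KS} obtained $4/3+c$ for a small $c>0$. After \cite{Sh,RS,B,Cu}, the real sum-product record is $135/101=1.3366\ldots$, due to Zhang, Wang and Zeng \cite{ZWZ}. The known sum-ratio exponents are likewise just above $4/3$.
\item \emph{Differences.} Solymosi's argument does not apply to $A-A$. Rudnev \cite{R} obtained the exponents $1+9/31$ for $\max(|A-A|,|A/A|)$ and $1+11/39$ for $\max(|A-A|,|AA|)$. Later improvements \cite{KR,Sh,B} remain below $4/3$.
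\item \emph{Few products, many sums.} If $|AA|=M|A|$, incidence geometry gives $|A-A|\ge(|A|/M)^{5/3}$ \cite{MRSS}. Mudgal \cite{M} obtained $|A+A|\ge|A|^2/M^{O(1)}$ from the subspace theorem and the weak polynomial Freiman--Ruzsa theorem of \cite{GGMT}.
\item \emph{Expanders.} Over $\R$, Bloom \cite{B} obtained the exponents $229/152$ for $\max_{u\in A}|A(A+u)|$ and $32/21$ for $|A(A+A)|$. Rudnev and Stevens \cite{RS} obtained $127/80$ for $|AA+AA|$.
\end{itemize}

Our results follow. Statements with $\pm$ hold for each sign separately.

\begin{theorem}\label{t:ratio}
For every $\delta>0$ and every finite $A\subset\C\setminus\{0\}$,
\[|A\pm A|\,|A/A|\gg_\delta|A|^{3-\delta}.\]
In particular, $\max(|A\pm A|,|A/A|)\gg_\delta|A|^{3/2-\delta}$.
\end{theorem}

Both arithmetic and geometric progressions show that the exponent $3$ is sharp. Ruzsa's inequality $|A|\,|A/A|\le|AA|^2$ gives the mirror image of Solymosi's bound.

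\begin{corollary}
For every finite $A\subset\C$ we have $|A\pm A|\,|AA|^2\gg_\delta|A|^{4-\delta}$. Thus $|AA|=M|A|$ implies $|A\pm A|\gg_\delta|A|^{2-\delta}/M^2$, and $\max(|A-A|,|AA|)\gg_\delta|A|^{4/3-\delta}$.
\end{corollary}

\begin{theorem}\label{t:pin}
Let $\delta>0$, and let $A\subset\C\setminus\{0\}$ be finite with $|A|$ large in terms of $\delta$. Then all but at most $|A|^{1-\delta}$ elements $u\in A$ satisfy $|A(A\pm u)|\ge|A|^{2-3\delta}$. Hence $A(A\pm A)$ and $AA\pm AA$ have at least $|A|^{2-o(1)}$ elements.
\end{theorem}

The exponent $2$ is sharp for $A=\{1,\dots,n\}$. By contrast, $AA+A$ can have as few as $|A|^{2-c}$ elements \cite{RSW}.

\begin{theorem}\label{t:prod}
For every finite $A\subset\R$ we have $|A+A|\,|AA|\gg_\delta|A|^{35/13-\delta}$. Hence
\[\max(|A+A|,|AA|)\gg_\delta|A|^{35/26-\delta},\qquad 35/26=1.3461\ldots.\]
\end{theorem}

We do not reach $3/2$ for product sets, and we do not settle the integer conjecture.

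\subsection*{The method}
Suppose that $|A+A|\,|A/A|$ is much smaller than $|A|^3$. For most $u,w\in A$ there are many $t$ with $tu,tw\in A$, and each gives a sum $t(u+w)\in A+A$. Fixing $u$ and this sum leaves a large set of possible $w$, which we call a piece. Section~\ref{s:pop} shows that $t$ can be restricted to a set with strong multiplicative structure. Section~\ref{s:rigid} uses the product formula to show that the average height distance within pieces is then essentially the same for \emph{every} decomposition into large pieces. Section~\ref{s:contract} uses the multiplicative structure to subdivide the pieces so that this average drops by a constant factor. This is a contradiction.

The height argument is an averaged relative of the gap principle for unit equations \cite{BS}, and it uses positivity of energy as in \cite{FRL}. The idea of applying the product formula to a combinatorial problem through random partitions at all places comes from the weak pinned distance theorem \cite{O}. Lemma~\ref{l:entropy} is modelled on the fibring inequality of \cite{GGMT}. Section~\ref{s:prod} uses Solymosi's rays \cite{So}, the clusters of Konyagin and Shkredov \cite{KS}, and the Katz--Koester inclusion \cite{KK}.

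\section{Conventions}

For Theorems \ref{t:ratio} and \ref{t:pin} we may assume that $A\subset\F^*$ for a number field $\F$. Indeed, consider the $\Q$-algebra generated by $A$ and the inverses of all nonzero numbers
\[a,\quad a-b,\quad (a\pm b)-(c\pm d),\quad ab-cd,\quad a(b\pm c)-d(e\pm f)\qquad(a,\dots,f\in A).\]
Its quotient by a maximal ideal is a number field, and the quotient map preserves all the counts we consider. No constant below depends on $\F$.

Let $n=|A|$ and let $\mu$ be the uniform probability measure on $A$. Fix $\iota\in\{1,-1\}$ and write $\bar u=\iota u$, so that $w-\bar u$ is a difference or a sum. Fix $0<\varepsilon\le1/240$ and put
\[\eta=n^{-14\varepsilon},\qquad\theta=n^{-30\varepsilon}.\]
We always take $n$ large in terms of $\varepsilon$ and the other fixed parameters, and $o(1)$ refers to this limit.

For a finitely supported measure $p\ge0$, let $|p|$ be its mass and $\Var_p$ the variance under $p/|p|$. If $\Phi$ takes values in a Hilbert space, then $|p|\Var_p\Phi=\min_z\sum_wp(w)\|\Phi(w)-z\|^2$. Hence
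\begin{equation}\label{e:super}
\sum_ip_i\le p\quad\Longrightarrow\quad\sum_i|p_i|\Var_{p_i}\Phi\le|p|\Var_p\Phi.
\end{equation}

For $0<r<1/2$, the \emph{$r$-range} of a finitely supported random variable $X$ is the interval $[a,b]$, where $a$ is least with $\Prob(X\le a)\ge r$ and $b$ is greatest with $\Prob(X\ge b)\ge r$. Each of $\Prob(X<a)$ and $\Prob(X>b)$ is less than $r$.

\section{Popular multipliers}\label{s:pop}

Let $\nu_k$ be the law of a product of $k$ independent uniform elements of $A$. Put
\[\langle t\rangle_k=\sum_x\sqrt{\nu_k(x)\nu_k(tx)}\in[0,1],\qquad G_k=\{t\in\F^*:\langle t\rangle_k\ge n^{-\varepsilon}\}.\]
Then $G_k=G_k^{-1}$, and $G_k\subset G_{k+1}$ by Cauchy--Schwarz. We write $H$ and $I$ for Shannon entropy and mutual information.

\begin{lemma}\label{l:entropy}
For every $\zeta>0$ there is $k$ with the following property. Let $X,Y$ be independent finitely supported random variables in an abelian group, with $H(X),H(Y)\le L$. Let $Z=X-Y$, and let $N$ be a sum of $k$ further independent copies of $Y$. Then $I(Y;Y+N\mid Z)\le\zeta L$.
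\end{lemma}

\begin{proof}
Let $T_m$ be a sum of $m$ independent copies of $X'-X''+Y'-Y''$, where primes denote fresh independent copies. Its law is symmetric. The numbers $a_m=I(X;X+T_m)$ and $b_m=I(Y;Y+T_m)$ lie in $[0,L]$ and are nonincreasing in $m$. The chain rule and data processing give
\begin{align*}
a_m+b_m&=I(X,Y;X+T_m,Y+T_m')\ge I(Z;Z+T_{2m})+I(Y;Y+T_m\mid Z),\\
I(Z;Z+T_{2m})&=I(X;X-Y+T_{2m})+I(Y;-Y+T_{2m})\ge a_{2m+1}+b_{2m+1}.
\end{align*}
Telescope over $m=1,3,7,\dots,2^r-1$. For one of these $m$, the variable $T=T_m$ satisfies
\[I(Y;Y+T\mid Z)\le2L/r,\qquad H(T)\le2^{r+2}L.\]

Take independent copies $(Y_j,Z_j)$ of $(Y,Z)$ for $1\le j\le k$. Put $\mathbf Z=(Z_1,\dots,Z_k)$ and $S_j=Y_1+\dots+Y_j$. The $Y_j$ remain independent given $\mathbf Z$, so
\[H(T+S_j\mid\mathbf Z)-H(T+S_{j-1}\mid\mathbf Z)=I(Y_j;T+S_j\mid\mathbf Z)\le I(Y_j;T+Y_j\mid Z_j)\le2L/r.\]
Thus $H(S_k\mid\mathbf Z)\le H(T+S_k\mid\mathbf Z)\le2^{r+2}L+2kL/r$. On the other hand,
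\[H(S_k\mid\mathbf Z)=\sum_jI(Y_j;S_j\mid\mathbf Z)\ge\sum_jI(Y_j;S_j\mid Z_j)\ge k\,I(Y;Y+N\mid Z).\]
The first inequality holds because the $Z_i$ with $i\ne j$ are independent of $(Y_j,Z_j)$. Now choose $r$ large, and then $k$.
\end{proof}

\begin{lemma}\label{l:popular}
For every $\beta>0$ there is $k=k(\beta,\varepsilon)$ with the following property. Let $B\subset\F^*$ with $1\le|B|\le n$. For at least a proportion $1-\beta$ of the pairs $(x,y)\in B\times A$, at least a proportion $n^{-\varepsilon}$ of the set $\{t:tx\in B,\ ty\in A\}$ lies in $G_k$.
\end{lemma}

\begin{proof}
Let $(X,Y)$ be uniform on $B\times A$ and let $Z=X/Y$. Apply Lemma~\ref{l:entropy} in $\F^*$ with $L=\log n$ and $\zeta=\varepsilon\beta/2$. Let $f(x,y)\in(0,1]$ be the average of $\langle t\rangle_k$ over the set in the statement.

Condition on $Z$. Let $p$ be the conditional law of $S=YN$, and let $Y'$ be a copy of $Y$ that is conditionally independent of it given $(S,Z)$. Expanding the expectation shows that
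\[f(X,Y)=\E\left[\frac{p(S)}{\sqrt{\nu_k(S/Y)\,\nu_k(S/Y')}}\ \middle|\ X,Y\right].\]
By Jensen's inequality,
\[\E\log\frac1f\le\E\log\frac{\nu_k(S/Y)}{p(S)}=I(Y;YN\mid Z)\le\tfrac12\varepsilon\beta\log n.\]
So $f\ge n^{-\varepsilon/2}$ with probability at least $1-\beta$. For such pairs the required proportion is at least $n^{-\varepsilon/2}-n^{-\varepsilon}\ge n^{-\varepsilon}$.
\end{proof}

\section{Rigidity from the product formula}\label{s:rigid}

\subsection{Partitions at all places and scales}
For each place $v$ of $\F$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and put $m_v=[\F_v:\Q_v]/[\F:\Q]$. The archimedean weights $m_v$ sum to $1$. The product formula says that $\sum_vm_v\log|x|_v=0$ for $x\in\F^*$.

Let $\Omega$ be the set of pairs $\omega=(v,s)$ with $s\in\R$, with the measure $\sum_vm_v\,ds$. Define
\[\varphi_{v,s}(x)=\begin{cases}1[\,|x|_v\le e^s\,]&v\text{ nonarchimedean},\\ \exp(-|x|_ve^{-s})&v\text{ archimedean}.\end{cases}\]
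In both cases $\int(\varphi_{v,s}(x)-\varphi_{v,s}(y))\,ds=\log|y/x|_v$. Therefore
\begin{equation}\label{e:pf}
\int_\Omega(\varphi_\omega(x)-\varphi_\omega(y))\,d\omega=0\qquad(x,y\in\F^*).
\end{equation}

For each $\omega$ there is a random equivalence relation $\sim$ on $A\cup(-A)$, whose law is invariant under negation, such that
\[\Prob(x\sim y)=\varphi_\omega(x-y).\]
For nonarchimedean $v$, use the partition into closed balls of radius $e^s$. For archimedean $v$, embed $\F$ in $\C$ and use the cells of a stationary isotropic Poisson line process. Normalise it so that on average $re^{-s}$ lines meet a segment of length $r$.

Let $U,W,W'$ be uniform on $A$, independent of each other and of the partition. Define the following functions of $\omega$:
\begin{align*}
h&=\E\varphi_\omega(W-\bar U),&h'&=\E\varphi_\omega(W-W'),\\
\alpha&=\Prob(W\sim\bar U\not\sim W'),&\gamma&=\Prob(W\sim W'\not\sim\bar U),\\
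\varrho&=\E\Var\bigl(\varphi_\omega(W-\bar U)\mid U\bigr),&\kappa&=\gamma-\alpha+\varrho.
\end{align*}
Let $\bar\mu$ be the law of $\bar U$. Sum the inequality $2\mu(C)\bar\mu(C)\le\mu(C)^2+\bar\mu(C)^2$ over cells $C$ and average over the partition. This gives $\gamma-\alpha=h'-h\ge0$. Since $\varphi_\omega(W-\bar U)$ is symmetric in $U$ and $W$, the Efron--Stein inequality bounds its variance by $2\varrho$. Thus
\begin{equation}\label{e:kappa}
\kappa\ge h'-h\ge0,\qquad\kappa\ge\varrho\ge\tfrac12\Var\varphi_\omega(W-\bar U).
\end{equation}

Let $[a_v,b_v]$ be the $\eta$-range of $V_v=\log|W-\bar U|_v$. Its endpoints are finite because $\Prob(W=\bar U)\le1/n<\eta$. Put $J_v=[a_v,b_v]$ for nonarchimedean $v$, and $J_v=[a_v-\log(1/\eta),\,b_v+\log(1/\eta)]$ for archimedean $v$. All but finitely many $J_v$ are single points. Finally, put
\[J=\{(v,s):s\in J_v\},\qquad\Gamma_v=\int_{J_v}\kappa\,ds,\qquad\Gamma=\int_J\kappa=\sum_vm_v\Gamma_v.\]

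\begin{lemma}\label{l:gamma}
The following hold, with absolute implied constants.
\begin{enumerate}
\item[(a)] $\Gamma_v\gg1$ for archimedean $v$. In particular, $\Gamma\gg1$.
\item[(b)] $\int_J\gamma\ll\Gamma$.
\item[(c)] $J$ has measure $O(\eta^{-2}\Gamma)$.
\item[(d)] For fixed $k$, every $t\in G_k$ satisfies $\bigl|\log|t|_v\bigr|\le n^{13\varepsilon}\Gamma_v$ at every place $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As a function of $s$, $h$ increases from at most $1/n$ to $1$, with derivative at most $1/e$. So $1/3\le h(s)\le2/3$ on an interval of length at least $e/3$. Take $s$ in this interval and put $s_1=s-\log2$. Both $s$ and $s_1$ lie in $J_v$, since otherwise $h(s)\ge(1-\eta)e^{-\eta}$ or $h(s)\le\eta+e^{-1/(2\eta)}$. As $\varphi_{v,s}^2=\varphi_{v,s_1}$, \eqref{e:kappa} gives
\[\Var\varphi_{v,s}(W-W')=h'(s_1)-h'(s)^2\le(h'-h)(s_1)+h(s_1)-h(s)^2\le\kappa(s_1)+2\kappa(s).\]
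Suppose the right side is at most a small constant $c$. Then $h'(s)\in[1/3,3/4]$. By Chebyshev's inequality, there are four points of $A$ whose six distances at $v$ are nonzero and agree up to a factor $1+O(\sqrt c)$. For small $c$ this is impossible in the plane. Hence $\kappa(s_1)+2\kappa(s)\gg1$, and integrating gives (a).

(b) Given $U$, the $\mu$-mass of the cell of $\bar U$ has mean $x=\E(\varphi\mid U)$, where $\varphi=\varphi_\omega(W-\bar U)$. By concavity, $\alpha\le\E\,x(1-x)=\varrho+\E\,\varphi(1-\varphi)$. The integral of $\varphi(1-\varphi)$ in $s$ is at most $\log2$ at archimedean places and is zero elsewhere. So $\int_J\gamma\le\Gamma+\log2\ll\Gamma$.

(c) We show that, for $r\ge\eta$ and $a<b$,
\begin{equation}\label{e:range}
\Prob(V_v\le a)\ge r\ \text{ and }\ \Prob(V_v\ge b)\ge r\quad\Longrightarrow\quad b-a\ll r^{-2}\Gamma_v.
\end{equation}
The hypothesis gives $[a,b]\subset J_v$. It also gives $\Var\varphi_{v,s}(W-\bar U)\gg r^2$ for $a<s<b$ in the nonarchimedean case, and for $a+1<s<b-1$ in the archimedean case. Now \eqref{e:kappa} and (a) give \eqref{e:range}. Taking $r=\eta$ and using (a) again gives (c).

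(d) Let $q=n^{-3\varepsilon}$, and let $[x_-,x_+]$ be the $q$-range of $\log|W|_v$. The set of $x$ with $\log|x|_v\notin[kx_-,kx_+]$ has $\nu_k$-mass at most $2kq$. If $\bigl|\log|t|_v\bigr|>k(x_+-x_-)$, then for every $x$ this set contains $x$ or $tx$. Cauchy--Schwarz then gives $\langle t\rangle_k\le2\sqrt{2kq}<n^{-\varepsilon}$. So it suffices to prove $x_+-x_-\ll q^{-4}\Gamma_v$.

Each of the events $\{|U|_v,|W|_v\le e^{x_-}\}$ and $\{|U|_v\le e^{x_-},\ |W|_v\ge e^{x_+}\}$ has probability at least $q^2\ge\eta$. For nonarchimedean $v$ with $x_+>x_-$, apply \eqref{e:range} with $(a,b)=(x_-,x_+)$. For archimedean $v$, use (a) if $x_+-x_-\le2$. Otherwise apply \eqref{e:range} with $(a,b)=(x_-+\log2,\,x_+-\log2)$.
\end{proof}

\subsection{Packings}
A \emph{piece} is a pair $(u,p)$, where $u\in A$ and $p$ is a nonzero measure on $A\setminus\{\bar u\}$. A \emph{packing} is a finite family $\cF$ of pieces $(u_i,p_i)$ whose \emph{deficit}
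\[d(u,w)=n^{-2}-\sum_{i:\,u_i=u}p_i(w)\]
is nonnegative on $A\times A$. We call a packing
\begin{itemize}
\item \emph{$k$-structured} if each set $\supp p_i-\bar u_i$ lies in $S_iG_k$ for some $S_i\in\F^*$;
\item \emph{$r$-flat} if $p_i(w)\le r|p_i|$ for all $i$ and $w$ (we use this term for single measures too);
\item \emph{$(\beta,r)$-full} if $d\le d_1+d_2$ with $d_1,d_2\ge0$, where all row and column sums of $d_1$ are at most $\beta/n$, and $d_2$ has total mass at most $r$.
\end{itemize}
Its \emph{dispersion} is
\[D(\cF)=\int_\Omega D_\omega\,d\omega,\qquad D_\omega=\sum_i|p_i|\Var_{p_i}\varphi_\omega(w-\bar u_i).\]

\begin{proposition}[Rigidity]\label{p:rigid}
There is an absolute constant $C_0\ge1$ such that, for fixed $k$, every $k$-structured, $\theta$-flat, $(\beta,3\theta)$-full packing satisfies
\[(1-C_0\beta-o(1))\,\Gamma\le D(\cF)\le(1+o(1))\,\Gamma.\]
\end{proposition}

\begin{proof}
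Give a triple $(i,w,w')$ the weight $p_i(w)p_i(w')/|p_i|$. For each $\omega$, define
\begin{align*}
\ell&=\text{the weighted sum of }\Prob(w\sim\bar u_i\not\sim w'),\\
g&=\text{the weighted sum of }\Prob(w\sim w'\not\sim\bar u_i).
\end{align*}
Let $g^*$ be the part of $g$ with $w\ne w'$. Flatness gives $g^*\ge g-\theta$. Triples with $w=w'$ contribute nothing to $\ell$. For the other triples, both probabilities are integrable on $\Omega$, and their difference is $\varphi_\omega(w-w')-\varphi_\omega(w-\bar u_i)$. So \eqref{e:pf} gives
\begin{equation}\label{e:balance}
\int_\Omega g^*=\int_\Omega\ell.
\end{equation}

\emph{Upper bounds.} Regard $\Phi_u(w)=1[w\sim\bar u]$ as a vector in $L^2$ of the random partition. Then $\ell=\sum_i|p_i|\Var_{p_i}\Phi_{u_i}$ and $\alpha=\E\Var_\mu\Phi_U$. Split $\Phi_u(w)$ orthogonally into the constant $\varphi_\omega(w-\bar u)$ and a part of mean zero. Applying \eqref{e:super} to each part gives
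\begin{equation}\label{e:upper}
D_\omega\le\varrho,\qquad0\le\ell-D_\omega\le\alpha-\varrho.
\end{equation}

\emph{A lower bound for $g$.} Fix the partition, and let $C_w$ be the cell of $w$. Since $p(C)^2/|p|\ge2p(C)\mu(C)-|p|\mu(C)^2$, we have
\[\sum_i\sum_{C\not\ni\bar u_i}\frac{p_i(C)^2}{|p_i|}\ge\sum_C\mu(C)^2(1-\bar\mu(C))-2\sum_{u,w}d(u,w)\,1[w\not\sim\bar u]\,\mu(C_w).\]
The left side has mean $g$, and the first sum on the right has mean $\gamma$. For a cell $C$, put $x=\mu(C)$ and $y=\bar\mu(C)$. The mass of $d_1$ on $\{w\in C,\ \bar u\notin C\}$ is at most $\beta\min(x,1-y)$. Moreover,
\[x\min(x,1-y)\le2x^2(1-y)+2y^2(1-x).\]
Indeed, the first term on the right suffices if $y\le1/2$ or $x\ge1/2$. Otherwise the left side is at most $1/4$, and the second term is at least $1/4$. By invariance under negation, $\sum_Cy^2(1-x)$ also has mean $\gamma$. Hence $g\ge\gamma-8\beta\gamma-6\theta$. With \eqref{e:upper}, this gives
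\begin{equation}\label{e:level}
g^*-\ell\ge\kappa-D_\omega-8\beta\gamma-7\theta.
\end{equation}

\emph{Scales outside $J$.} Fix $v$ and a triple of positive weight. Put $V=\log|w-\bar u_i|_v$ and $V'=\log|w'-\bar u_i|_v$. The packing is structured, so Lemma~\ref{l:gamma}(d) gives $|V-V'|\le2n^{13\varepsilon}\Gamma_v$. Also,
\[\Prob(w\sim\bar u_i\not\sim w')\le\min\bigl(\varphi_{v,s}(w-\bar u_i),\ 1-\varphi_{v,s}(w'-\bar u_i)\bigr).\]
Suppose $s$ is at distance $z>0$ from the interval between $V$ and $V'$. Then this bound is zero for nonarchimedean $v$, and at most $e^{-z}$ for archimedean $v$. By Lemma~\ref{l:gamma}(a), its integral over $\R$ is $O(n^{13\varepsilon}\Gamma_v)$. If $V,V'\in[a_v,b_v]$, its integral outside $J_v$ is $O(\eta\Gamma_v)$. The remaining triples have total weight at most $4\eta$. Summing over $v$ gives
\begin{equation}\label{e:tail}
\int_{\Omega\setminus J}\ell\ll\eta n^{13\varepsilon}\Gamma=o(\Gamma).
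\end{equation}

By \eqref{e:upper} and \eqref{e:tail}, $D(\cF)\le\int_J\varrho+o(\Gamma)\le(1+o(1))\Gamma$. By \eqref{e:balance} and \eqref{e:tail}, $\int_J(g^*-\ell)\le o(\Gamma)$. Integrate \eqref{e:level} over $J$, and use Lemma~\ref{l:gamma}(b),(c) together with $\theta\eta^{-2}=n^{-2\varepsilon}$. This gives the lower bound.
\end{proof}

\section{Contraction}\label{s:contract}

For $t\in\F^*$ put $\psi(t)=\int_\Omega|\varphi_\omega(t)-\varphi_\omega(1)|^2\,d\omega$. For a finitely supported measure $p$ on $\F^*$ put
\[D(p)=|p|\int_\Omega\Var_p\varphi_\omega\,d\omega=\frac1{2|p|}\sum_{t,t'}p(t)p(t')\psi(t/t').\]
This is unchanged by dilating $p$. The dispersion of a packing is the sum of $D$ over the images of its pieces under $w\mapsto w-\bar u_i$.

The function $s\mapsto\varphi_{v,s}(t)$ is the translate by $\log|t|_v$ of a distribution function, namely that of a point mass or of the Gumbel law. Plancherel's theorem therefore gives
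\begin{equation}\label{e:fourier}
\psi(t)=\int|1-\chi(t)|^2\,d\sigma,\qquad D(p)=|p|\int\Var_p\chi\,d\sigma.
\end{equation}
Here $\chi=\chi_{v,y}$ is the character $t\mapsto|t|_v^{iy}$ with $y\in\R$, and
\[d\sigma=\sum_vm_v\frac{w_v(y)\,dy}{2\pi y^2},\qquad w_v(y)=\begin{cases}1&v\text{ nonarchimedean},\\ \pi y/\sinh(\pi y)&v\text{ archimedean}.\end{cases}\]
Each $w_v$ is nonincreasing in $|y|$. By \eqref{e:fourier}, $\psi(t^{-1})=\psi(t)$ and $\sqrt{\psi(tt')}\le\sqrt{\psi(t)}+\sqrt{\psi(t')}$.

For a random variable $T$, write $D(T)$ for $D$ of its law. Write $D(T\mid X)$ for the average of $D$ over its conditional laws given $X$.

\begin{lemma}\label{l:fourier}
Let $X,X'$ be finitely supported random elements of $\F^*$, not necessarily independent. Put $T=X'/X$ and $d=D(T)$. If $\Lambda>0$ satisfies $\Lambda\ge d$ and $\Lambda\ge D(X)+D(X')$, then
\[\min\bigl(D(T\mid X),D(T\mid X')\bigr)\le d-\frac{d^4}{400\Lambda^3}.\]
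\end{lemma}

\begin{proof}
We may assume $d>0$. For each $\chi$ put
\begin{gather*}
a=\Var\chi(T),\qquad b=\Var\chi(X)+\Var\chi(X'),\\
e=\Var\E(\chi(T)\mid X)+\Var\E(\chi(T)\mid X').
\end{gather*}
Then $\int a\,d\sigma=d$ and $\int b\,d\sigma\le\Lambda$. It suffices to show that $\int e\,d\sigma\ge d^4/(200\Lambda^3)$.

Let $f,z,z'$ be the means of $\chi(T),\chi(X),\chi(X')$. In this proof only, a bar denotes complex conjugation. We have
\[z'-fz=\E(\chi(T)-f)(\chi(X)-z),\qquad z-\bar fz'=\E\,\overline{(\chi(T)-f)}\,(\chi(X')-z').\]
Since $az=(z-\bar fz')+\bar f(z'-fz)$, conditioning and Cauchy--Schwarz give $a|z|\le\sqrt{eb}$. Where $b\le1/2$ we have $|z|^2\ge1/2$, and hence $a^2\le2eb$.

Let $\lambda=\lceil4\Lambda/d\rceil\le5\Lambda/d$. We have $a(v,\lambda y)\le\lambda^2a(v,y)$, $w_v(\lambda y)\le w_v(y)$ and $a\le1$. Therefore
\begin{align*}
\lambda^2\int_{b\le1/2}a\,d\sigma&\ge\sum_vm_v\int_{b(v,y)\le1/2}a(v,\lambda y)\frac{w_v(\lambda y)\,dy}{2\pi y^2}\\
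&\ge\lambda d-\sigma\{b>1/2\}\ge\lambda d-2\Lambda\ge\lambda d/2.
\end{align*}
So $\int_{b\le1/2}a\,d\sigma\ge d^2/(10\Lambda)$. By Cauchy--Schwarz, the square of this integral is at most $2\Lambda\int e\,d\sigma$.
\end{proof}

\begin{lemma}\label{l:graph}
Put $Q=n^\varepsilon$ and $r=\lceil k/\varepsilon\rceil$. Let $B\subset G_k$ with $|B|\ge16Q^3/\theta$. Suppose that, for some $t_0\in\F^*$ and $\rho>0$, we have $\psi(t/t_0)\le\rho$ for all $t\in B$. Then there are finitely supported random variables $T\in B$ and $X$ such that every conditional law of $T$ given $X$ is $\theta$-flat, and
\[D(T\mid X)\le D(T)-\frac{D(T)^4}{400(2r+2)^6\rho^3}.\]
\end{lemma}

\begin{proof}
Form a bipartite graph on two copies of $\supp\nu_k$, joining $x$ to $x'$ when $x'/x\in B$. It has at most $2Q^r$ vertices and maximum degree at most $|B|$. Let $\Delta$ be the largest minimum degree of a subgraph. By repeatedly deleting a vertex of least degree, orient the edges so that all outdegrees are at most $\Delta$. Cauchy--Schwarz, applied to the tails and heads of the edges, gives
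\[\frac{|B|}Q\le\sum_{t\in B}\langle t\rangle_k=\sum_{\text{edges }xx'}\sqrt{\nu_k(x)\nu_k(x')}\le\sqrt{2\Delta}\sqrt{2|B|}.\]
Hence $\Delta\ge|B|/(4Q^2)$.

In a subgraph of minimum degree $\Delta$, let $\mathcal B_j$ be the ball of radius $j$ about a fixed vertex. For some $j\le r$ we have $|\mathcal B_{j+1}|\le2Q|\mathcal B_j|$. Then $\mathcal B_{j+1}$ spans at least $\Delta|\mathcal B_j|/2\ge\Delta|\mathcal B_{j+1}|/(4Q)$ edges. So it contains a subgraph of minimum degree at least $\Delta/(4Q)\ge1/\theta$.

Let $(X,X')$ be a uniformly random edge of this last subgraph, and let $T=X'/X$. Given either endpoint, $T$ is uniform on at least $1/\theta$ values. Two vertices $x_1,x_2$ on the same side are joined in the original graph by a path of even length at most $2r+2$. Their ratio is thus an alternating product of at most $2r+2$ elements of $B/t_0$, and $\psi(x_1/x_2)\le\Lambda:=(2r+2)^2\rho$. It follows that $D(X)+D(X')\le\Lambda$. Also $D(T)\le2\rho\le\Lambda$. Apply Lemma~\ref{l:fourier} and condition on the better endpoint.
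\end{proof}

\begin{proposition}[Contraction]\label{p:contract}
For each $k$ there is $c=c(k,\varepsilon)>0$ with the following property. For every $\theta^3$-flat measure $p$ on $G_k$, there are finitely many $\theta$-flat measures $p_i$ with
\[\sum_ip_i\le p,\qquad\sum_i|p_i|\ge(1-2\theta)|p|,\qquad\sum_iD(p_i)\le(1-c)D(p).\]
\end{proposition}

\begin{proof}
Normalise $|p|=1$ and write $D=D(p)$. If $D=0$, keep $p$. Otherwise choose $t_0$ with $\sum_tp(t)\psi(t/t_0)\le2D$. Discard the $t$ with $\psi(t/t_0)>2D/\theta$, which have mass at most $\theta$. For each remaining $t$, let $\rho(t)$ be the least of $D,2D,4D,\dots$ that is at least $\psi(t/t_0)$. The values of $\rho$ split these points into $O(\log n)$ classes, and $\sum_tp(t)\rho(t)\le5D$.

Treat each class as follows. While the remaining measure has at least $16Q^3/\theta$ points in its support, apply Lemma~\ref{l:graph} to that support. Subtract the largest multiple of the law of $T$ that leaves the measure nonnegative. Each step removes a support point, so the process stops. The total mass left in all classes is $O(Q^3\theta^2\log n)$, which is at most $\theta$.

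Suppose step $j$ subtracts mass $q_j$, has $D(T)=d_j$, and takes place in the class with $\rho=\rho_j$. Split each subtracted measure according to the value of $X$. The resulting measures are the $p_i$. By Lemma~\ref{l:graph}, for some $c_1=c_1(k,\varepsilon)>0$,
\[\sum_iD(p_i)\le\sum_jq_jd_j-c_1\sum_jq_jd_j^4/\rho_j^3.\]
By \eqref{e:super}, $\sum_jq_jd_j\le D$. If this sum is at most $D/2$, we are done. Otherwise H\"older's inequality gives
\[\sum_jq_jd_j^4/\rho_j^3\ge\frac{(\sum_jq_jd_j)^4}{(\sum_jq_j\rho_j)^3}\ge\frac D{2000}.\qedhere\]
\end{proof}

The constant $c$ depends on $k$, and in Lemma~\ref{l:popular} the integer $k$ depends on $\beta$. To avoid circularity we combine the two propositions using two sets of parameters.

\begin{proposition}\label{p:key}
Let $\beta_1=1/(4C_0)$. For every $k_1$ there is $\beta_2>0$ such that the following holds for each fixed $k_2\ge k_1$ and large $n$. No $k_2$-structured, $\theta^3$-flat, $(\beta_2,\theta)$-full packing $\cF$ has a subfamily $\cF_1$ that is $k_1$-structured and $(\beta_1,\theta)$-full.
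\end{proposition}

\begin{proof}
Let $c=c(k_1,\varepsilon)$ and $\beta_2=c/(4C_0)$. Suppose $\cF$ and $\cF_1$ exist. Proposition~\ref{p:rigid} gives $D(\cF)\le(1+o(1))\Gamma$ and $D(\cF_1)\ge(3/4-o(1))\Gamma$.

Subdivide each piece of $\cF_1$ by Proposition~\ref{p:contract}, using the map $w\mapsto(w-\bar u_i)/S_i$. Keep the other pieces of $\cF$. The new packing $\cF'$ is $k_2$-structured, $\theta$-flat and $(\beta_2,3\theta)$-full. Hence
\[(1-c/4-o(1))\Gamma\le D(\cF')\le D(\cF)-cD(\cF_1)\le(1-3c/4+o(1))\Gamma.\]
This is impossible, because $\Gamma>0$.
\end{proof}

\section{Proofs of Theorems \ref{t:ratio} and \ref{t:pin}}

Let $0<\delta\le1$ and take $\varepsilon=\delta/240$, so that $n^{-\delta}=\theta^8$. Let $r(\lambda)$ be the number of $(x,y)\in A^2$ with $y/x=\lambda$. We prove a stronger form of Theorem~\ref{t:ratio}.

\begin{theorem}\label{t:strong}
Let $|A-\iota A|=Kn$, with $n$ large in terms of $\delta$. Then at least $n^{2-\delta}$ pairs $(u,w)\in A^2$ satisfy $r(w/u)\le n^\delta K$.
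\end{theorem}

These pairs determine at least $n^{2-2\delta}/K$ ratios, so Theorem~\ref{t:ratio} follows.

\begin{proof}
Suppose not, and put $R=n^\delta K$. Then all but $\theta^8n^2$ pairs have their ratio in the set $P=\{\lambda:r(\lambda)>R\}$, and $|P|\le n^2/R$.

Call $(u,w)$ \emph{$k$-good} if at least $\theta^3R$ elements $t\in G_k$ satisfy $tu,tw\in A$, and \emph{$k$-bad} otherwise. This relation is symmetric, and a good pair stays good when $k$ increases.

\emph{Claim.} For each $\beta>0$ there is $k=k(\beta,\varepsilon)$ such that fewer than $\theta^2n$ elements of $A$ have more than $\beta n$ $k$-bad partners.

Take $k$ from Lemma~\ref{l:popular} with $\beta/2$ in place of $\beta$. Suppose the set $B$ of such elements has size at least $\theta^2n$, and choose $(x,y)\in B\times A$ uniformly. The probability that $y/x\notin P$ is at most $\theta^6$. The probability that $y/x$ lies in $P$ and has fewer than $n^\varepsilon\theta^3R$ representations in $B\times A$ is at most
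\[\frac{|P|\,n^\varepsilon\theta^3R}{\theta^2n^2}\le n^\varepsilon\theta.\]
By Lemma~\ref{l:popular}, $(x,y)$ is therefore $k$-bad with probability at most $\beta/2+o(1)$. This contradicts the definition of $B$ and proves the claim.

Use the claim to choose $k_1$ for $\beta_1$. Take $\beta_2$ from Proposition~\ref{p:key}, and use the claim again to choose $k_2\ge k_1$ for $\beta_2$.

For each $k_2$-good pair $(u,w)$ with $w\ne\bar u$, let $j\in\{1,2\}$ be least such that the pair is $k_j$-good. Spread mass $n^{-2}$ evenly over the triples $(u,w,t)$ with $t\in G_{k_j}$ and $tu,tw\in A$. Group all these triples by the value of
\[(j,u,S),\qquad S=t(w-\bar u)\in A-\iota A.\]
Within a group, $w$ determines $t$, and $w-\bar u\in SG_{k_j}$. So each group gives a piece whose atoms have mass at most $(\theta^3Rn^2)^{-1}$. There are at most $2Kn^2$ groups. Discard those of mass less than $(\theta^6Rn^2)^{-1}$. This loses mass at most $2K/(\theta^6R)=2\theta^2$.

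The remaining packing $\cF$ is $k_2$-structured and $\theta^3$-flat. Let $d_1$ be the part of its deficit on $k_2$-bad pairs that avoid the exceptional elements of the claim. Its row and column sums are at most $\beta_2/n$. The rest of the deficit comes from exceptional elements, pairs with $w=\bar u$, and discarded groups. It has mass at most $2\theta^2+1/n+2\theta^2\le\theta$. So $\cF$ is $(\beta_2,\theta)$-full.

In the same way, the pieces with $j=1$ form a $k_1$-structured, $(\beta_1,\theta)$-full subfamily. This contradicts Proposition~\ref{p:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pin}]
We first find one $u\in A$ with $|A(A-\bar u)|\ge n^{2-\delta}$. Suppose there is none, and take $k$ from Lemma~\ref{l:popular} with $\beta=1/2$.

Fix $u$, and let $A_1\subset A\setminus\{\bar u\}$ have at least $\theta^2n$ elements. Put $B=\{1/(w-\bar u):w\in A_1\}$. The ratios $y/x$ with $(x,y)\in B\times A$ take at most $\theta^8n^2$ values. So for all but a proportion $\theta$ of these pairs, the ratio has at least $\theta^{-5}$ representations. Lemma~\ref{l:popular} gives some $x\in B$ such that $tx\in B$ for at least $n^{-\varepsilon}\theta^{-5}\ge\theta^{-3}$ elements $t\in G_k$. Thus at least $\theta^{-3}$ elements $w\in A_1$ satisfy $w-\bar u\in x^{-1}G_k$.

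Make these elements a piece, with mass $n^{-2}$ on each. Starting from $A\setminus\{\bar u\}$, remove such pieces until fewer than $\theta^2n$ elements remain. Doing this for every $u$ gives a $k$-structured, $\theta^3$-flat, $(0,\theta)$-full packing. This contradicts Proposition~\ref{p:key} with $\cF_1=\cF$.

Finally, suppose that the set $A_0$ of $u\in A$ with $|A(A-\bar u)|<n^{2-3\delta}$ has more than $n^{1-\delta}$ elements. Applying the first part to $A_0$ gives $u\in A_0$ with $|A_0(A_0-\bar u)|\ge n^{(1-\delta)(2-\delta)}\ge n^{2-3\delta}$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:prod}}\label{s:prod}

The notation in this section is independent of the previous ones. We may assume that $A\subset\R_{>0}$ and that $A$ is large. Fix a small $\delta>0$. Write $X\lesssim Y$ for $X\ll_\delta|A|^{C\delta}Y$ with $C$ absolute.

For a finite set $B\subset\R_{>0}$, put $B_\lambda=B\cap\lambda^{-1}B$, and let $E(B)=\sum_\lambda|B_\lambda|^2$ be its multiplicative energy. If some subset containing at least half of $A$ has energy less than $|A|^{-\delta}E(A)$, replace $A$ by that subset. This can happen only $O(1/\delta)$ times. So we may assume that $E(A')\gtrsim E(A)$ whenever $A'\subset A$ and $|A'|\ge|A|/2$.

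Write $n=|A|$, $|A+A|=Kn$ and $|AA|=Mn$. We must show that $KM\gtrsim n^{9/13}$, so we may assume $KM\le n^{9/13}$.

\emph{Step 1: a set of multipliers.} By Theorem~\ref{t:strong} and dyadic pigeonholing, there is $f_0\lesssim K$ such that $\gtrsim n^2/f_0$ ratios $\lambda$ satisfy $f_0\le|A_\lambda|<2f_0$. We have $AA_\lambda\subset(AA)_\lambda$ and $\sum_\lambda|(AA)_\lambda|=M^2n^2$. So one of these sets $F=A_\lambda$ satisfies $|AF|\lesssim M^2f$, where $f=|F|\lesssim K$. Put $T=|AF|/n\ge1$. Then
\begin{equation}\label{e:F}
\frac f{T^4}\gtrsim\frac{n^4}{M^8f^3}\gtrsim\frac{n^4}{M^8K^3}.
\end{equation}

\emph{Step 2: popular slopes.} Let $A^+$ be the set of numbers with at least $f/(8T)$ representations as $az$ with $(a,z)\in A\times F$. At most $nf/8$ such pairs have $az\notin A^+$. Hence
\[A'=\{a\in A:\ az\in A^+\text{ for at least }3f/4\text{ elements }z\in F\}\]
has at least $n/2$ elements. Since $1_{A^+}\le(8T/f)\sum_{z\in F}1_{zA}$, the triangle inequality for the norm $E^{1/4}$ gives $E(A^+)\le(8T)^4E(A)$.

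By dyadic pigeonholing there are $L$ slopes $\lambda$ with $\tau\le|A'_\lambda|<2\tau$, where
\[L\tau^2\gtrsim E(A')\gtrsim E(A)\ge n^3/M.\]
After discarding at most half of them, we may assume that all satisfy $|A^+_\lambda|\lesssim T^2\tau$. From $L\tau\le n^2$ and $\tau\le n$ we get
\begin{equation}\label{e:large}
\min(L,\tau)\gtrsim n/M\ge n^{4/13}K.
\end{equation}

\emph{Step 3: an incidence bound.} The Szemer\'edi--Trotter theorem \cite{ST} says that $m$ points and $l$ lines in $\R^2$ have $O((ml)^{2/3}+m+l)$ incidences. Take one of our slopes $\lambda$, a real number $c\ne0$, and finite sets $Y,Z\subset\R$.

Let $(x,y)\in A'_\lambda\times Y$ satisfy $cx+y\in Z$. At least $f/2$ elements $z\in F$ have $xz\in A^+_\lambda$. Each gives an incidence between the point $(xz,cx+y)\in A^+_\lambda\times Z$ and the line $X\mapsto(c/z)X+y$. All these incidences are distinct. So the number of such pairs $(x,y)$ is
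\begin{equation}\label{e:ST}
\ll f^{-1/3}\bigl(|A^+_\lambda||Y||Z|\bigr)^{2/3}+|Y|+|A^+_\lambda||Z|/f.
\end{equation}

\emph{Step 4: clusters.} Put $P_\lambda=\{(x,\lambda x):x\in A'_\lambda\}\subset A\times A$. For $2\le N\le L$, form $\lfloor L/N\rfloor$ disjoint clusters of $N$ consecutive slopes. In each cluster, consider unordered pairs $\{p,q\}$ of points from different sets $P_\lambda$. Their sums lie in $(A+A)^2$, and sums from different clusters lie in disjoint sectors.

Call a pair \emph{repeated} if another pair in its cluster has the same sum. The other pair must then use a slope $\lambda'$ different from those of $p$ and $q$. Let $\pi(x,y)=y-\lambda'x$. Then $\pi(p)+\pi(q)$ lies in the image of the cluster under $\pi$, which has at most $2N\tau$ elements. Fix the slopes of $p$ and $q$, apply \eqref{e:ST}, and sum over $\lambda'$. The proportion of repeated pairs is
\[\lesssim\left(\frac{T^4N^5}f\right)^{1/3}+\frac N\tau+\frac{T^2N^2}f.\]

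Let $N_0=n^{-C_1\delta}(f/T^4)^{1/5}$, where $C_1$ is a large absolute constant. If $N_0\ge2$, take $N=\lfloor N_0\rfloor$. By \eqref{e:large} and $f\lesssim K$, we then have $N\le L$, and at most half of the pairs are repeated. If $N_0<2$, take $N=2$, and then no pair is repeated. In both cases
\[K^2n^2\gg(L/N)N^2\tau^2\gtrsim(f/T^4)^{1/5}\,n^3/M.\]
With \eqref{e:F}, this gives $(K^2M/n)^5\gtrsim n^4/(M^8K^3)$, that is, $(KM)^{13}\gtrsim n^9$. Since $\delta$ was arbitrary, Theorem~\ref{t:prod} follows. \qed

\begin{thebibliography}{99}
\bibitem{BS} F. Beukers and H. P. Schlickewei, \emph{The equation $x+y=1$ in finitely generated groups}, Acta Arith. 78 (1996).
\bibitem{B} T. F. Bloom, \emph{Control and its applications in additive combinatorics}, arXiv:2501.09470.
\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
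\bibitem{Cu} A. Cushman, \emph{A note on the sum-product problem and the convex sumset problem}, arXiv:2512.13849.
\bibitem{ES} P. Erd\H os and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.
\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).
\bibitem{KK} N. H. Katz and P. Koester, \emph{On additive doubling and energy}, SIAM J. Discrete Math. 24 (2010), 1684--1693.
\bibitem{KR} S. V. Konyagin and M. Rudnev, \emph{New sum product type estimates}, arXiv:1207.6785.
\bibitem{KS} S. V. Konyagin and I. D. Shkredov, \emph{On sum sets of sets having small product set}, arXiv:1503.05771.
\bibitem{M} A. Mudgal, \emph{An Elekes--R\'onyai theorem for sets with few products}, Int. Math. Res. Not. (2024).
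\bibitem{MRSS} B. Murphy, M. Rudnev, I. D. Shkredov and Yu. N. Shteinikov, \emph{On the few products, many sums problem}, arXiv:1712.00410.
\bibitem{O} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, 2026, github.com/openai/math.
\bibitem{RSW} O. Roche-Newton, C. Schildkraut and A. Warren, \emph{More sum-product type counterexamples: products with shifts and $AA+A$}, arXiv:2606.24583.
\bibitem{R} M. Rudnev, \emph{On new sum-product type estimates}, arXiv:1111.4977.
\bibitem{RS} M. Rudnev and S. Stevens, \emph{An update on the sum-product problem}, Math. Proc. Cambridge Philos. Soc. 173 (2022).
\bibitem{Sh} G. Shakan, \emph{On higher energy decompositions and the sum-product phenomenon}, Math. Proc. Cambridge Philos. Soc. 167 (2019).
\bibitem{So} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.
\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica 3 (1983), 381--392.
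\bibitem{ZWZ} K. Zhang, Y. Wang and Y. Zeng, \emph{A refined sum-product estimate via higher energies}, arXiv:2609.25711.
\end{thebibliography}

\end{document}
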